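\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mor}{Map}
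\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Calabi-Yau compactifications, spherical functors, and the monodromy of noncommutative families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne's semisimplicity theorem and his global invariant cycle theorem are shown to fail for smooth and proper families of dg categories, even when the base is a projective curve and every fiber is a connected Calabi-Yau category. The ingredients are (i) a spherical functor to the derived category of an abelian variety whose twist is the identity, (ii) a criterion for a fiber product of two smooth categories to be smooth and proper, and (iii) the construction, in families, of smooth and proper Calabi-Yau compactifications of certain open Calabi-Yau varieties.
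\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the extent to which the Hodge theory of smooth projective morphisms survives in derived noncommutative geometry. We show that two of its basic global theorems do not. Precise statements are collected in \S\ref{subsec:results}. We first recall the problem and describe the geometry behind the counterexamples.

\subsection{Noncommutative Hodge theory: families and monodromy.}\label{subsec:hodge}

Let $X\to B$ be a smooth projective morphism, with $B$ a smooth connected complex variety, and let $b\in B$. Deligne \cite[4.2.6, 4.1.1]{Del} proved that
\begin{itemize}
\item[-] the monodromy representation of $\pi_1(B,b)$ on $H^*(X_b,\CC)$ is semisimple;
\item[-] every monodromy invariant class on $X_b$ is the restriction of a class on $X$.
\end{itemize}

In noncommutative geometry, $X$ is replaced by a category $\calc$ that is smooth and proper over $B$, and cohomology by periodic cyclic homology. The groups $\HP_*(\calc_b)$ are the fibers of a vector bundle on $B$ with a flat Gauss-Manin connection \cite{Get,PVV}, so they carry an action of $\pi_1(B,b)$. A good deal of classical Hodge theory is known in this generality. Kaledin \cite{Kal} proved that the Hodge-to-de Rham spectral sequence degenerates. Petrov, Vaintrob and Vologodsky \cite{PVV} proved that the Gauss-Manin connection has regular singularities and quasi-unipotent local monodromy. Brav, Gao and Wang \cite{BGW} have recently shown that the Hochschild groups of a smooth and proper Calabi-Yau category obey the same degree bounds as those of a variety. The program of Katzarkov, Kontsevich and Pantev \cite{KKP} predicts that periodic cyclic homology behaves like the cohomology of a projective manifold. One is thus led to ask:

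\begin{question}\label{q:deligne}
Let $\calc$ be smooth and proper over $B$.
\begin{enumerate}
\item Is the representation of $\pi_1(B,b)$ on $\HP_*(\calc_b)$ semisimple?
\item Is the restriction map $\HP_*(\calc/\CC)\to\HP_*(\calc_b)^{\pi_1(B,b)}$ surjective?
\end{enumerate}
If not, do these statements hold when the fibers are Calabi-Yau?
\end{question}

Both statements hold if $\calc$ is \emph{of geometric origin}, that is, a $B$-linear semiorthogonal component of $\Perf(X)$ for a smooth projective $X\to B$. Indeed, the homology of $\calc$ is then a direct summand of that of $X$. This is the setting in which Perry \cite{Per22} develops the Hodge theory of families of categories. In the negative direction, Efimov \cite{Efi} disproved the versions of the degeneration conjecture that assume only smoothness or only properness. We know of no earlier answer to Question \ref{q:deligne}, where both are assumed.

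\subsection{Open varieties, nodal curves and spherical functors.}\label{subsec:open}

It is easy to violate Deligne's theorems with \emph{open} Calabi-Yau varieties. Let $Y$ be a projective manifold with a volume form $\sigma$, and let $U\to Y$ be a $\Gm$-torsor with local fiber coordinate $z$. Then $U$ has the volume form $\sigma\wedge dz/z$. When the torsor moves in a family, the class of this form can have nontrivial unipotent monodromy. However, the class has a residue, so it does not extend to any smooth projective compactification of $U$.

\begin{question}\label{q:compactify}
Can $\Perf(U)$ be a localization of a smooth and proper Calabi-Yau category, with Calabi-Yau structure restricting to $\sigma\wedge dz/z$?
\end{question}

There is a singular Calabi-Yau compactification $Z$ of $U$, obtained by replacing each fiber $\Gm$ by a nodal cubic. The category $\Coh(Z)$ is smooth. It fails to be proper because its Ext groups become $2$-periodic in large positive degrees, where they agree with those of the singularity category. Suppose we had a second smooth category with the same periodic behavior in large \emph{negative} degrees. Then we could glue the two, just as one glues $\CC[\beta]$ and $\CC[\beta^{-1}]$ to get a projective line. We call such categories positive and negative \emph{caps}.

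This way of gluing is modeled on the description of Fukaya categories of surfaces by pair-of-pants decompositions, due to Lee \cite{Lee} and Pascaleff-Sibilla \cite{PS}. The nodal cubic is mirror to a punctured torus \cite{LP}, and two punctured tori make a closed surface of genus two. The Fukaya category of that surface has no $\ZZ$-grading (compare \cite{Sei}), which reflects the fact that both halves are positive caps. The real task is therefore to find a negative cap. We obtain one from a spherical functor whose twist is the identity. That functor is assembled from double covers, using the gluing of spherical functors of Katzarkov, Pandit and Spaide \cite{KPS}.

\subsection{Main results}\label{subsec:results}

Fix an elliptic curve $E$ and put $A=E^{26}$. Our first result answers Question \ref{q:compactify} whenever $A$ is a factor of $Y$, and it does so in families.

\begin{thm}\label{thm:compactification}
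Let $B$ be a smooth quasi-projective variety. Let $V\to B$ be a smooth projective morphism whose fibers are connected, of dimension $e$, and have trivial canonical bundle. Put $Y=A\times V$ and $d=27+e$, and let $U\to Y$ be a $\Gm$-torsor. There is a smooth and proper $B$-linear category $\calc$, with a $B$-linear localization $\calc\to\Perf(U)$, such that for every closed point $b\in B$:
\begin{enumerate}
\item the Serre functor of $\calc_b$ is $[d]$, and $\HH^0(\calc_b)=\CC$;
\item $\calc_b$ has a Calabi-Yau structure $\Omega\in\HC^-_d(\calc_b)$ whose image in $\HC^-_d(\Perf(U_b))=H^0(U_b,\Omega^d_{U_b})$ is $\sigma\wedge dz/z$, where $\sigma$ is a volume form on $Y_b$.
\end{enumerate}
\end{thm}

It follows that every part of Question \ref{q:deligne} has a negative answer.

\begin{thm}\label{thm:semisimple}
For every $d\geq 27$ there is a smooth and proper category $\calc$ over the elliptic curve $E$, with connected $d$-Calabi-Yau fibers, such that the representation of $\pi_1(E,b)$ on $\HP_d(\calc_b)$ is not semisimple.
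\end{thm}

\begin{thm}\label{thm:invariant}
For every $d\geq 27$ there is a smooth and proper category $\calc$ over $\PP^1$, with connected $d$-Calabi-Yau fibers, such that $\HP_d(\calc/\CC)\to\HP_d(\calc_b)$ is not surjective for any closed point $b$. Since $\PP^1$ is simply connected, the global invariant cycle theorem fails for $\calc$.
\end{thm}

In particular, these families are not of geometric origin. We make no claim that the bound $27$ is optimal.

\subsection{Organization of the paper}

Section \ref{sec:spherical} constructs the spherical functor with trivial twist. Section \ref{sec:gluing}, which is independent of it, defines caps and proves that a positive and a negative cap glue to a smooth and proper category. The two caps that we need are built in Section \ref{sec:caps}. Section \ref{sec:cy} proves Theorem \ref{thm:compactification}, and Section \ref{sec:monodromy} deduces Theorems \ref{thm:semisimple} and \ref{thm:invariant} from its statement alone. Section \ref{sec:further} lists some remaining questions.

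\subsection{Notation and conventions}\label{subsec:notation}

We work over $\CC$, and refer to \cite{Per19} for linear categories over a base.

\begin{itemize}
\item[-] A \emph{category} is a small, idempotent complete, $\CC$-linear stable $\infty$-category. Quotients are idempotent completed, and \emph{generation} allows direct summands. We write $\Mor(x,y)$ for mapping complexes and $S_{\calx}$ for the Serre functor. Complexes are graded cohomologically, except for $\HH_*$, $\HC^-_*$ and $\HP_*$.

\item[-] $\Coh(Z)$ is the bounded derived category of coherent sheaves, and $\Sg(Z)=\Coh(Z)/\Perf(Z)$.

\item[-] $B$ is a smooth quasi-projective variety. A \emph{$B$-linear} category is a module over $\Perf(B)$. It has mapping objects $\sHom_B(x,y)\in\QCoh(B)$, and it is \emph{proper} if these are perfect.

\item[-] A functor $f$ and its extension to Ind-completions have the same name, and $f^R$ is the right adjoint of the extension. We identify $\Ind(\calx^{\op}\otimes_B\caly)$ with the category of continuous $B$-linear functors $\Ind\calx\to\Ind\caly$. Then $f^{\op}\otimes g$ acts by $\Phi\mapsto g\Phi f^R$, and its right adjoint acts by $\Psi\mapsto g^R\Psi f$. The category $\calx$ is \emph{smooth} if $\id_{\calx}$ is compact in $\Ind(\calx^{\op}\otimes_B\calx)$.

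\item[-] A functor $f:\calx\to\caly$ is a \emph{localization} if it identifies $\caly$ with $\calx/\ker f$. Equivalently, $f^R$ is fully faithful and the kernel of $f$ on $\Ind\calx$ is generated by objects of $\calx$. In that case $y\oplus y[1]$ is in the essential image of $f$ for each $y\in\caly$, by the theorem of Thomason and Neeman \cite{Nee}. Localizations induce long exact sequences in Hochschild homology.

\item[-] $\beta$ is a variable of degree $2$. We put $\cale[\beta]=\cale\otimes\Perf(\CC[\beta])$, and define $\cale[\beta^{\pm1}]$ in the same way.
\end{itemize}

\section{A spherical functor with trivial twist}\label{sec:spherical}

In this section we write a negative shift of $\Perf(A)$ as a short product of involutions, and then convert this relation into a spherical functor. Throughout, $n=26=\dim A$ and $\cala=\Perf(A)$.

\begin{notation}\label{not:spherical}
A functor $F:\caln\to\cala$ between smooth and proper categories has a left adjoint $L$ and a right adjoint $R$. Its \emph{twist} and \emph{cotwist} are
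\[
T=\cofib(FR\to\id_{\cala}),\qquad C=\fib(\id_{\caln}\to RF).
\]
The functor is \emph{spherical} if both are equivalences. By the main theorem of Anno and Logvinenko \cite{AL}, a spherical functor satisfies
\begin{equation}\label{eq:AL}
R\simeq LT[-1],\qquad T^{-1}\simeq\fib(\id_{\cala}\to FL),\qquad C^{-1}\simeq\cofib(LF\to\id_{\caln}).
\end{equation}
\end{notation}

\begin{thm}\label{thm:trivial-twist}
There are a smooth and proper category $\caln$ and a spherical functor $F:\caln\to\cala$ such that
\begin{enumerate}
\item $T\simeq\id_{\cala}$ and $C\simeq S_{\caln}[-n-1]$;
\item $\HH_i(\caln)=0$ for $|i|\geq n$;
\item $\cala$ is generated by those objects $Fx$ that are coherent sheaves.
\end{enumerate}
\end{thm}

The proof follows Construction \ref{constr:N}. We start with the relation.

\begin{defn}
An autoequivalence of $\cala$ is an \emph{odd involution} if it has the form $g\iota^*g^{-1}$. Here $g$ is an autoequivalence, and $\iota$ is an involution of the variety $A$ that acts by $-1$ on $H^0(A,\Omega^n_A)$.
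\end{defn}

\begin{lem}\label{lem:relation}
There are odd involutions $\gamma_j=g_j\iota_j^*g_j^{-1}$, for $1\le j\le 26$, such that $g_{26}=\id$ and
\[
\gamma_1\gamma_2\cdots\gamma_{26}\simeq[-26].
\]
\end{lem}

\begin{proof}
Let $o\in E$ be the origin. The spherical twists $t_0=T_{\calo_o}=\calo(o)\otimes-$ and $w_0=T_{\calo_E}$ of $\Perf(E)$ satisfy $t_0w_0t_0\simeq w_0t_0w_0$ and $(t_0w_0)^6\simeq[2]$; see \cite[\S3d]{ST}. An autoequivalence determines its Fourier-Mukai kernel up to isomorphism, so these are relations between kernels.

Write $A=P\times P$ with $P=E^{13}$, and let $\Theta=\calo(o)^{\boxtimes13}$, a symmetric line bundle on $P$. Let $t$ and $w$ be the autoequivalences of $\cala$ that act trivially on the first factor $P$, and by $t_0^{\boxtimes13}$ and $w_0^{\boxtimes13}$ on the second. Then
\[
t=p_2^*\Theta\otimes-,\qquad twt\simeq wtw,\qquad (tw)^6\simeq[26].
\]
The braid relation shows that $w$ is conjugate to $t$, and that
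\[
(tw)^3\simeq (t^2w)^2\simeq t^2\cdot wt^2w^{-1}\cdot w^2 .
\]
Hence $[-26]$ is a product of six conjugates of $t^{-2}$.

Now consider the involutions $\iota_\pm(x,y)=(x\pm y,-y)$ of $P\times P$. They act on the volume form by $(-1)^{13}=-1$. Let $H=p_1^*\Theta$ and $h=H\otimes-$. The parallelogram law for a symmetric line bundle reads
\[
\iota_+^*H\otimes\iota_-^*H\simeq H^2\otimes p_2^*\Theta^2 .
\]
Since $(h\iota_\pm^*h^{-1})\iota_\pm^*$ is tensor product with $H\otimes\iota_\pm^*H^{-1}$, we obtain
\[
t^{-2}\simeq(h\iota_+^*h^{-1})\,\iota_+^*\,(h\iota_-^*h^{-1})\,\iota_-^*.
\]
Thus $[-26]$ is a product of $24$ odd involutions. Finally, set $\gamma_{25}=\gamma_{26}=\iota_+^*$.
\end{proof}

\begin{construction}\label{constr:N}
Let $\pi_j:A\to[A/\iota_j]$ be the map to the quotient stack. Put $\caln_j=\Perf([A/\iota_j])$ and $F_j=g_j\pi_j^*:\caln_j\to\cala$. The category $\caln_j$ is smooth and proper. The counit $\pi_j^*\pi_{j*}=\id\oplus\,\iota_j^*\to\id$ is the first projection, so the twist of $F_j$ is $\gamma_j[1]$.

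We recall the gluing construction of \cite[\S3.2]{KPS}; see also \cite{HLS,Bar}. Given two functors $F':\caln'\to\cala$ and $F'':\caln''\to\cala$ with adjoints, one forms the category of triples $(x',x'',f:F'x'\to F''x'')$ and sends a triple to $\cofib(f)$. The twist of the resulting functor is the composite $T'T''$ of the two twists. Iterating, we obtain a functor $F:\caln\to\cala$ with the following properties:
\begin{itemize}
\item[-] there is a semiorthogonal decomposition $\caln=\langle\caln_1,\dots,\caln_{26}\rangle$, and $F|_{\caln_j}\simeq F_j$;
\item[-] for $x\in\caln_i$ and $y\in\caln_j$, the map $\Mor(x,y)\to\Mor(Fx,Fy)$ is an equivalence if $i<j$, and $\Mor(x,y)=0$ if $i>j$;
\item[-] the twist of $F$ is $(\gamma_1[1])\cdots(\gamma_{26}[1])$.
\end{itemize}
The category $\caln$ is glued from smooth and proper categories along perfect bimodules, so it is smooth and proper \cite{Orl}.
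\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:trivial-twist}]
Lemma \ref{lem:relation} gives $T\simeq\id$. For a coherent sheaf $G$ on $A$ we have $F_{26}\pi_{26*}G=G\oplus\iota_{26}^*G$, which proves (3).

By the orbifold decomposition of Hochschild homology \cite{Bara}, $\HH_*(\caln_j)$ is the sum of the $\iota_j$-invariants in $\HH_*(A)$ and the Hochschild homology of the fixed locus of $\iota_j$. The fixed locus has dimension less than $n$, and $\iota_j$ acts by $-1$ on $\HH_{\pm n}(A)$. Additivity now gives (2).

To compute the cotwist, we check that $F$ has a weak relative Calabi-Yau structure in the sense of \cite{KPS,BD}. Let $\phi:\HH_*(\cala)\to\CC[-n]$ be the Serre trace of a volume form. Consider the maps of $\caln$-bimodules
\begin{equation}\label{eq:relCY}
\Mor(x,y)\longrightarrow\Mor(Fx,Fy)\simeq\Mor(Fy,Fx)^\vee[-n]\longrightarrow\Mor(y,x)^\vee[-n].
\end{equation}
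Their composite is classified by $\phi\circ\HH_*(F)\in\HH_{-n}(\caln)^\vee=0$, so we may choose a nullhomotopy of it. We claim that this makes \eqref{eq:relCY} a fiber sequence.

It suffices to take $x\in\caln_i$ and $y\in\caln_j$, and to show that \eqref{eq:relCY} is then short exact on cohomology. If $i<j$, the first map is an equivalence and the last term vanishes. If $i>j$, the first term vanishes and the last map is an equivalence. If $i=j$, we may assume $g_j=\id$, because $g_j$ only rescales $\phi$. The first map is then the inclusion of the $\iota_j$-invariants. As $\phi$ is anti-invariant, the last map is the projection onto the anti-invariants. This proves the claim.

Since $\Mor(Fx,Fy)=\Mor(x,RFy)$, the claim says that $\cofib(\id\to RF)\simeq S_{\caln}[-n]$. Thus (1) holds, and in particular $F$ is spherical.
\end{proof}

\section{Caps and the gluing theorem}\label{sec:gluing}

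Here we isolate the conditions under which two categories glue to a smooth and proper one. Fix a smooth and proper $B$-linear category $\cale$, and put $\calu=\cale[\beta^{\pm1}]$. This category is smooth over $B$, and $\beta$ defines an invertible natural transformation $\id_{\calu}\to\id_{\calu}[2]$.

\begin{defn}\label{def:cap}
A \emph{positive cap} for $\calu$ over $B$ is a $B$-linear functor $r:\calx\to\calu$ such that
\begin{enumerate}
\item $\calx$ is smooth over $B$, and the image of $r$ generates $\calu$;
\item for all $x,y\in\calx$, the cohomology sheaves of $\sHom_B(x,y)$ are coherent, and vanish in degrees $\ll0$;
\item for all $x,y\in\calx$, the map $\sHom_B(x,y)\to\sHom_B(rx,ry)$ is an isomorphism on cohomology sheaves in degrees $\gg0$.
\end{enumerate}
A \emph{negative cap} is defined by interchanging $\ll0$ and $\gg0$. The bounds may depend on $x$ and $y$, so (2) and (3) can be checked on generators.
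\end{defn}

\begin{thm}\label{thm:gluing}
Let $r_+:\calx_+\to\calu$ be a positive cap and $r_-:\calx_-\to\calu$ a negative cap. Form the pullback
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
\calc\ar[r]^{p_+}\ar[d]_{p_-}&\calx_+\ar[d]^{r_+}\\
\calx_-\ar[r]_{r_-}&\calu .
}}
\end{equation}
\begin{enumerate}
\item All four functors are localizations, and $p_\pm$ restricts to an equivalence $\ker p_\mp\simeq\ker r_\pm$.
\item For each $B$-linear category $\cald$, the square remains a pullback after applying $\Ind(-\otimes_B\cald)$. In particular, the formation of $\calc$ commutes with passage to a fiber.
\item $\calc$ is smooth and proper over $B$.
\end{enumerate}
\end{thm}

We first show that a cap is a localization at a central element.

\begin{lem}\label{lem:central}
Let $r:\calx\to\calu$ be a positive cap. For all $N\gg0$ there is a $B$-linear natural transformation $u:\id_{\calx}\to\id_{\calx}[2N]$ with $ru\simeq\beta^Nr$. The functor $r$ is a localization, and its kernel is generated by the objects $\cofib(u_x)$ for $x\in\calx$. The same holds for a negative cap with $N\ll0$.
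\end{lem}

\begin{proof}
We treat the positive case; the negative case is obtained by reversing the bounds. Let $Q=\cofib(\id\to r^Rr)$. By Definition \ref{def:cap}(3), and because $B$ has finite cohomological dimension, $\Mor(x,Qy)$ is bounded above for all $x,y\in\calx$. These are the mapping complexes into $Q$ from a set of compact generators of $\Ind(\calx^{\op}\otimes_B\calx)$. Since $\id_{\calx}$ is compact, $\Mor(\id,Q)$ is also bounded above. Hence
\[
\Mor(\id,\id)\to\Mor(\id,r^Rr)=\Mor(r,r)
\]
is surjective on cohomology in large degrees, and $\beta^Nr$ lifts to some $u$.

For $y\in\calx$, let $y_\infty=\colim(y\to y[2N]\to y[4N]\to\cdots)$, with transition maps given by $u$. Then $ry\to ry_\infty$ is an equivalence. Definition \ref{def:cap}(3) shows that $\sHom_B(x,y_\infty)\to\sHom_B(rx,ry_\infty)$ is an equivalence for all $x\in\calx$. Therefore $y_\infty\simeq r^Rry$.

It follows that the counit $rr^R\to\id$ is invertible on the generators $ry$ of $\calu$, so $r^R$ is fully faithful. It also follows that $Qy$ lies in the localizing subcategory generated by $\cofib(u_y)$. Now $Q$ is continuous, and $Qy\simeq y[1]$ whenever $y\in\Ind\calx$ is killed by $r$. So the kernel of $r$ is generated as stated.
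\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
For (1) we use Thomason's argument for compact generation. Let $\widehat{\calc}=\Ind\calx_+\times_{\Ind\calu}\Ind\calx_-$. An object of $\widehat\calc$ with compact components is compact. The projection $p_-$ has the fully faithful right adjoint $x\mapsto(r_+^Rr_-x,x)$. Its kernel on $\widehat\calc$ is the kernel of $r_+$ on $\Ind\calx_+$, which by Lemma \ref{lem:central} is generated by objects of $\calc$.

Suppose that $c\in\widehat\calc$ is right orthogonal to $\calc$. Then $c\simeq p_-^Rp_-c$. For $x\in\calx_-$, the object $r_-(x\oplus x[1])$ lifts to $\calx_+$, so $x\oplus x[1]$ lifts to $\calc$. Hence $\Mor(x,p_-c)=0$ for all $x$, and $c=0$. This shows that $\widehat\calc=\Ind\calc$, and (1) follows by symmetry. Part (2) holds because $\Ind\cald$ is dualizable over $\QCoh(B)$, so that tensoring with it preserves limits.

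We turn to properness. For $c,c'\in\calc$ there is a fiber sequence
\[
\sHom_B(c,c')\to\sHom_B(p_+c,p_+c')\oplus\sHom_B(p_-c,p_-c')\to\sHom_B(r_+p_+c,r_+p_+c').
\]
The last two terms have coherent cohomology sheaves. By Definition \ref{def:cap}, the second map is an isomorphism on cohomology in degrees $\gg0$ and in degrees $\ll0$. So $\sHom_B(c,c')$ is bounded and coherent. It is perfect because $B$ is smooth.

It remains to prove smoothness. The opposite of a cap is a cap, so we can apply (2) in each variable of $\calc^{\op}\otimes_B\calc$. Thus $\id_{\calc}$ is compact provided that its four images
\[
p_+p_+^R\simeq\id_{\calx_+},\qquad p_-p_-^R\simeq\id_{\calx_-},\qquad p_-p_+^R\simeq r_-^Rr_+,\qquad p_+p_-^R\simeq r_+^Rr_-
\]
are compact. The first two are compact by hypothesis. We treat the third; the fourth is symmetric.

Consider the localization
\[
\pi=r_+^{\op}\otimes r_-:\calx_+^{\op}\otimes_B\calx_-\to\calu^{\op}\otimes_B\calu .
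\]
We have $r_-^Rr_+=\pi^R\Delta$, where $\Delta$ is the compact object corresponding to $\id_{\calu}$. By Lemma \ref{lem:central}, choose $N\gg0$ and lifts $u$ of $\beta^N$ to $\calx_+$ and $v$ of $\beta^{-N}$ to $\calx_-$. Then $\zeta=u\otimes v$ is a degree zero endomorphism of the identity functor of $\calx_+^{\op}\otimes_B\calx_-$. It lifts $\beta^N\otimes\beta^{-N}$, which acts as the identity on $\Delta$. Choose a compact object $m$ with $\pi m\simeq\Delta\oplus\Delta[1]$, and put
\[
m'=\cofib(1-\zeta:m\to m).
\]
Then $\pi m'\simeq\pi m\oplus\pi m[1]$ contains $\Delta$ as a summand.

On the other hand, $1-\zeta$ acts nilpotently on its own cone $m'$. So $\zeta$ is invertible on $m'$, and hence so are the commuting transformations $u\otimes1$ and $1\otimes v$. The kernel of $\pi$ is generated by the objects $\cofib(u_x)\otimes y$ and $x\otimes\cofib(v_y)$, and on each of these one of the two transformations is nilpotent. Therefore $m'$ is right orthogonal to $\ker\pi$, that is, $m'\simeq\pi^R\pi m'$. So $\pi^R\Delta$ is a summand of the compact object $m'$.
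\end{proof}

\section{Two Calabi-Yau caps}\label{sec:caps}

We now construct the caps to which Theorem \ref{thm:gluing} will be applied. The two subsections are independent of each other. Both use some standard facts about Calabi-Yau structures on smooth categories, which we record first.

\begin{rmk}\label{rmk:leftCY}
Let $\calx$ be smooth over $\CC$, with inverse dualizing functor $\id^!_{\calx}$. Then $\HH_*(\calx)\simeq\Mor(\id^!_{\calx},\id_{\calx})$. A class $\Omega\in\HH_d(\calx)$ is \emph{nondegenerate} if the corresponding map $\id_{\calx}^![d]\to\id_{\calx}$ is an equivalence. A \emph{Calabi-Yau structure} is a lift of such a class to $\HC^-_d(\calx)$. We use the following facts from \cite{Kel08,Kel11,BD}.
\begin{enumerate}
\item If $\calx$ is also proper, then $\id_{\calx}^!\simeq S_{\calx}^{-1}$.
\item If $f:\calx\to\caly$ is a localization, then $\caly$ is smooth, $\id_{\caly}^!\simeq f\id_{\calx}^!f^R$, and $f_*\Omega$ corresponds to the transformation $f\Omega f^R$. In particular, $f_*$ preserves nondegeneracy.
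\item If $k\in\calx$ and $\Mor(x,k)$ is perfect for all $x\in\calx$, then $\Mor(k,x)^\vee\simeq\Mor(\id_{\calx}^!x,k)$, naturally in $x$.
\item Let $Z$ be a separated Gorenstein scheme of finite type and pure dimension $d$. Then $\Coh(Z)$ is smooth \cite{Lun}. Its Hochschild homology vanishes above degree $d$, and $\HH_d(\Coh(Z))=H^0(Z,\omega_Z)$, compatibly with restriction to open subsets. A trivialization of $\omega_Z$ gives a nondegenerate class \cite[\S5.2]{BD}.
\end{enumerate}
\end{rmk}

\subsection{A negative cap from a trivial twist}

Let $F:\caln\to\cala$ be as in Theorem \ref{thm:trivial-twist}. Let $\calp\subset\caln$ be the subcategory generated by the image of $L$, and let $q:\caln\to\calw=\caln/\calp$ be the quotient.

\begin{prop}\label{prop:negative}
There is a negative cap $r:\calw\to\cala[\beta^{\pm1}]$ over $\operatorname{Spec}\CC$. It induces an isomorphism on $\HH_i$ for all $i\geq n+1$. Moreover, $\HH_{n+1}(\calw)$ contains a nondegenerate class.
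\end{prop}

The first step is to identify $\calp$. Let $\Lambda=\CC[\epsilon]/(\epsilon^2)$, with $\epsilon$ in degree $-1$.

\begin{lem}\label{lem:P}
There is an equivalence $\cala\otimes\Perf(\Lambda)\simeq\calp$ that sends $a\otimes\Lambda$ to $La$, naturally in $a$.
\end{lem}

\begin{proof}
Since $T\simeq\id$, \eqref{eq:AL} gives a fiber sequence $\id\to\id\to FL$ whose second map is the unit. The first map lies in $\HH^0(\cala)=\CC$. It is not invertible because $FL\neq0$, so it vanishes. We may therefore choose $\epsilon:\id[1]\to FL$ which, together with the unit, gives $\id\oplus\id[1]\simeq FL$.

The dg algebra $D=\End(L)\simeq\Mor(\id,FL)$ has cohomology $\HH^*(\cala)\oplus\HH^*(\cala)[1]$, which lies in degrees $\geq-1$. Hence its truncation $\tau_{\leq0}D$ is quasi-isomorphic to a dg algebra concentrated in degrees $-1$ and $0$. In such an algebra, any cocycle representing $\epsilon$ has square zero. We obtain an algebra map $\Lambda\to D$, and thus a functor $\cala\otimes\Perf(\Lambda)\to\calp$ sending $a\otimes\Lambda$ to $La$. On mapping complexes this functor is
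\[
\Mor(a,a')\otimes\Lambda\to\Mor(La,La')=\Mor(a,FLa'),
\]
which is an equivalence by the choice of $\epsilon$. The objects $La$ generate $\calp$, so the lemma follows.
\end{proof}

\begin{construction}\label{constr:rho}
By Lemma \ref{lem:P}, $\Ind\calp$ is the category of $\Lambda$-modules in $\QCoh(A)$. Let $\calb\subset\Ind\calp$ be the full subcategory of modules whose underlying complex on $A$ is perfect. Since $\Lambda$ is connective and $H^0(\Lambda)=\CC$, the category $\calb$ has a bounded t-structure. Its heart consists of the objects $G\otimes\CC$, where $G$ is a coherent sheaf and $\CC$ is the trivial $\Lambda$-module. We have $\End_\Lambda(\CC)=\CC[\beta]$, and the cone of $\beta$ is a shift of $\Lambda$. Therefore
\[
\calb\simeq\cala[\beta],\qquad\calb/\calp\simeq\cala[\beta^{\pm1}].
\]

Let $\rho:\Ind\caln\to\Ind\calp$ be the right adjoint of the inclusion. The complex underlying $\rho x$ is $Fx$, so $\rho$ maps $\caln$ into $\calb$. It is the identity on $\calp$. Thus it induces a functor $r$ that fits in a commutative square
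\begin{equation}\label{eq:Nsquare}
\vcenter{\xymatrix{
\caln\ar[r]^{q}\ar[d]_{\rho}&\calw\ar[d]^{r}\\
\cala[\beta]\ar[r]&\cala[\beta^{\pm1}].
}}
\end{equation}
\end{construction}

\begin{proof}[Proof of Proposition \ref{prop:negative}]
We claim that, for $x,y\in\caln$, the square of mapping complexes induced by \eqref{eq:Nsquare} is a pullback. The map between the fibers of its rows is
\[
\colim_{p\in\calp_{/y}}\Mor_{\caln}(x,p)\to\colim_{p\in\calp_{/\rho y}}\Mor_{\calb}(\rho x,p),
\]
and the two index categories agree by adjunction. So it suffices to show that the cofiber $x'\in\Ind\caln$ of the counit $\rho x\to x$ is left orthogonal to $\calp$. Now $x'$ is right orthogonal to the image of $L$, so $Fx'=0$. Hence $x'$ is left orthogonal to the image of $R$. By \eqref{eq:AL} we have $R\simeq L[-1]$, and the claim follows.

The complex $\Mor_{\caln}(x,y)$ is perfect over $\CC$, and $K=\Mor_{\calb}(\rho x,\rho y)$ is perfect over $\CC[\beta]$. The claim gives a fiber sequence
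\[
\Mor_{\caln}(x,y)\to\Mor_{\calw}(qx,qy)\oplus K\to K[\beta^{-1}].
\]
The cohomology of $K$ vanishes in degrees $\ll0$, and maps isomorphically to that of $K[\beta^{-1}]$ in degrees $\gg0$. Therefore the cohomology of $\Mor_{\calw}(qx,qy)$ is finite-dimensional in each degree, vanishes in degrees $\gg0$, and maps isomorphically to that of $K[\beta^{-1}]$ in degrees $\ll0$.

The category $\calw$ is smooth by Remark \ref{rmk:leftCY}(2). If $Fx$ is a sheaf, then $\rho x$ lies in the heart of $\calb$, so $\rho x\simeq Fx\otimes\CC$. By Theorem \ref{thm:trivial-twist}(3) such objects generate $\calb$. We have shown that $r$ is a negative cap.

The rows of \eqref{eq:Nsquare} are localizations with the same kernel. Hence there is an exact sequence
\[
\HH_i(\caln)\to\HH_i(\calw)\oplus\HH_i(\cala[\beta])\to\HH_i(\cala[\beta^{\pm1}])\to\HH_{i-1}(\caln).
\]
Let $i\geq n+1$. The outer terms vanish by Theorem \ref{thm:trivial-twist}(2). Also $\HH_i(\cala[\beta])=0$, because $\HH_*(\CC[\beta])=\CC[\beta]\oplus\CC[\beta]\,d\beta$ lies in homological degrees $\leq0$. This proves the second assertion.

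Finally, \eqref{eq:AL} and Theorem \ref{thm:trivial-twist}(1) give a fiber sequence $LF\to\id_{\caln}\to S_{\caln}^{-1}[n+1]$. Apply $q(-)q^R$. Since $qL=0$, Remark \ref{rmk:leftCY} yields $\id_{\calw}\simeq\id_{\calw}^![n+1]$, which is the last assertion.
\end{proof}

\subsection{A positive cap from a nodal cubic}

Let $Y\to B$ be a smooth projective morphism, and let $U\to Y$ be a $\Gm$-torsor.

\begin{construction}\label{constr:Z}
Let $\Gamma$ be the nodal cubic obtained from $\PP^1$ by identifying $0$ with $\infty$, with its action of $\Gm$. Let $Z=U\times^{\Gm}\Gamma$. This scheme is a Zariski locally trivial $\Gamma$-bundle over $Y$. It is proper over $Y$, and contains $U$ as an open subset. The invariant form $dz/z$ trivializes $\omega_{Z/Y}$.

Let $\Gamma'=\{z_1z_2=0\}\subset\mathbb A^2$, where $z_1$ and $z_2$ have weights $1$ and $-1$. Map $\Gamma'$ to $\Gamma$ by $z=z_1$ on one axis and $z=1/z_2$ on the other. This map is equivariant and \'etale, and the origin is the only point over the node. Put $Z'=U\times^{\Gm}\Gamma'$, which is affine over $Y$ and \'etale over $Z$.
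\end{construction}

\begin{prop}\label{prop:positive}
There is a $Y$-linear equivalence $\Sg(Z')\simeq\Perf(Y)[\beta^{\pm1}]$, and the composite
\[
r_+:\Coh(Z)\to\Coh(Z')\to\Sg(Z')\simeq\Perf(Y)[\beta^{\pm1}]
\]
is a positive cap over $B$. Its formation commutes with passage to a fiber over $b\in B$.
\end{prop}

\begin{proof}
Let $Y^\circ\subset Y$ be an affine open subset over which $U$ is trivial. By the K\"unneth formula for coherent sheaves \cite[\S4]{Gai}, the base change of $\Coh(Z)$ to $Y^\circ$ is
\[
\Coh(\Gamma\times Y^\circ)\simeq\Coh(\Gamma)\otimes\Perf(Y^\circ).
\]
The same holds for $\Coh(Z')$ and $\Sg(Z')$. We also use that, on an affine Gorenstein scheme, the Ext groups between two objects of $\Coh$ agree with those in $\Sg$ in large degrees \cite{Buc}.

The equivalence is a form of Kn\"orrer periodicity. Let $G$ be the structure sheaf of the component $\{z_2=0\}$ of $Z'$. The coordinates $z_1,z_2$ are sections of mutually inverse line bundles. So multiplication by $z_2$ and $z_1$ in turn gives a $2$-periodic resolution of $G$ by line bundles. It defines a class $\beta\in\Ext^2(G,G)$ with perfect cone. The resolution also shows that $\mathcal Ext^{2j}(G,G)=\calo_Y\beta^j$ for $j\geq1$, and that the odd Ext sheaves vanish.

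Consequently $\sHom_Y(G,G)\simeq\calo_Y[\beta^{\pm1}]$ in $\Sg(Z')$. Since $\CC[\beta]$ is a free associative algebra, the pair $(G,\beta)$ defines a $Y$-linear functor $\Perf(Y)[\beta^{\pm1}]\to\Sg(Z')$, and we have shown that it is fully faithful. Generation by the image of a $Y$-linear functor can be tested locally on $Y$, as it amounts to conservativity of the right adjoint. Locally it holds because $\Sg(\Gamma')$ is generated by the structure sheaf of the origin, which is the cone of $z_1$ on the structure sheaf of the axis.

Next, $\Coh(\Gamma)\to\Sg(\Gamma')$ is a positive cap over $\operatorname{Spec}\CC$. Indeed, $\Coh(\Gamma)$ is smooth, and the structure sheaf of the node maps to a generator. Ext groups on $\Gamma$ are finite-dimensional and vanish in degrees $\ll0$. In large degrees the Ext sheaves are supported at the node, so the Ext groups on $\Gamma$ agree with those on $\Gamma'$, and hence with those in $\Sg(\Gamma')$.

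The conditions of Definition \ref{def:cap} are Zariski local on the base, so $r_+$ is a positive cap over $Y$. It is then a positive cap over $B$, because $Y\to B$ is smooth and projective. Finally, the pullback functor $\Coh(Z)\otimes_B\Perf(b)\to\Coh(Z_b)$ is an equivalence by the local product description, and the pair $(G,\beta)$ restricts to the corresponding pair on $Z'_b$.
\end{proof}

\section{Calabi-Yau compactifications}\label{sec:cy}

This section contains the proof of Theorem \ref{thm:compactification}. We use the notation of that theorem, so that $Y=A\times V$ and $d=n+e+1$.

\begin{construction}\label{constr:C}
Put $\calu=\Perf(Y)[\beta^{\pm1}]=\cala[\beta^{\pm1}]\otimes\Perf(V)$. Let $\calx_+=\Coh(Z)$ be the positive cap of Proposition \ref{prop:positive}. Let
\[
\calx_-=\calw\otimes\Perf(V),\qquad r_-=r\otimes\id .
\]
Since $\Perf(V)$ is smooth and proper over $B$, Proposition \ref{prop:negative} shows that $r_-$ is a negative cap over $B$. Define $\calc=\calx_+\times_{\calu}\calx_-$.
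\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:compactification}]
By Theorem \ref{thm:gluing}, $\calc$ is smooth and proper over $B$, and $\calc\to\Coh(Z)\to\Perf(U)$ is a composite of localizations. The construction commutes with passage to fibers, so from now on we assume that $B$ is a point.

We begin by constructing the class $\Omega$. The Hochschild homology of $V$ lies in degrees $\le e$. So Proposition \ref{prop:negative} and the K\"unneth formula show that
\begin{equation}\label{eq:topiso}
r_{-*}:\HH_i(\calx_-)\xrightarrow{\ \sim\ }\HH_i(\calu)\qquad\text{for } i\geq d.
\end{equation}
By Theorem \ref{thm:gluing}(1), the square \eqref{eq:square} gives a Mayer-Vietoris sequence in Hochschild homology. Combined with \eqref{eq:topiso}, it shows that $p_{+*}:\HH_i(\calc)\to\HH_i(\Coh(Z))$ is an isomorphism for $i\geq d$.

The scheme $Z$ is proper, reduced, connected and Gorenstein of dimension $d$, and $\sigma\wedge dz/z$ trivializes $\omega_Z$. By Remark \ref{rmk:leftCY}(4), we have $\HH_i(\calc)=0$ for $i>d$, and $\HH_d(\calc)$ is spanned by a class $\Omega$ that maps to $\sigma\wedge dz/z$. The vanishing gives $\HC^-_d(\calc)=\HH_d(\calc)$. It remains only to show that $\Omega$ is nondegenerate. Indeed, this will give $S_{\calc}\simeq[d]$ and $\HH^0(\calc)\simeq\HH_d(\calc)=\CC$.

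We first show that the classes $\Omega_\pm=p_{\pm*}\Omega$ are nondegenerate. For $\Omega_+$ this is Remark \ref{rmk:leftCY}(4). It follows that $r_{-*}\Omega_-=r_{+*}\Omega_+$ is nondegenerate. By Proposition \ref{prop:negative}, and because $V$ has trivial canonical bundle, there is some nondegenerate class $\Omega'\in\HH_d(\calx_-)$. Write $\Omega_-=\xi\,\Omega'$ with $\xi\in\HH^0(\calx_-)$. The classes $\Omega'$ and $r_{-*}\Omega'$ identify the ring homomorphism
\[
\HH^0(\calx_-)\to\HH^0(\calu),\qquad\eta\mapsto r_-\eta\, r_-^R,
\]
with the map \eqref{eq:topiso} for $i=d$. So it is an isomorphism. The image of $\xi$ is the ratio of two nondegenerate classes, hence a unit. Thus $\xi$ is a unit, and $\Omega_-$ is nondegenerate.

Next we show that $S_{\calc}^{-1}$ preserves $\ker p_-$ and $\ker p_+$. Let $k\in\ker p_-$. For all $c\in\calc$ we have
\[
\Mor(k,c)=\Mor(p_+k,p_+c),\qquad\Mor(c,k)=\Mor(p_+c,p_+k).
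\]
Since $r_+p_+k=0$, Definition \ref{def:cap} shows that $\Mor(x,p_+k)$ is perfect for every $x\in\calx_+$. Remark \ref{rmk:leftCY}(3) and the nondegeneracy of $\Omega_+$ now give $\Mor(k,c)^\vee\simeq\Mor(c,k[d])$, naturally in $c$. Hence $S_{\calc}k\simeq k[d]$. The same argument with $\Omega_-$ applies to $k\in\ker p_+$.

Finally, let $\Phi$ be the cofiber of $\Omega:S_{\calc}^{-1}[d]\to\id_{\calc}$. We have just seen that $\Phi$ preserves the kernel of $p_\pm$ on $\Ind\calc$. The fiber of $c\to p_\pm^Rp_\pm c$ lies in this kernel, so
\[
p_\pm\Phi\simeq(p_\pm\Phi p_\pm^R)\,p_\pm .
\]
By Remark \ref{rmk:leftCY}(2), $p_\pm\Phi p_\pm^R$ is the cofiber of $\Omega_\pm$, which is zero. The functors $p_+$ and $p_-$ are jointly conservative, so $\Phi=0$.
\end{proof}

\section{Monodromy and invariant cycles}\label{sec:monodromy}

We now reduce Theorems \ref{thm:semisimple} and \ref{thm:invariant} to the topology of circle bundles. We use two standard properties of the Gauss-Manin connection \cite{Get,PVV}. First, a $B$-linear functor induces a horizontal map on relative periodic cyclic homology. Second, for a smooth morphism $U\to B$, the Hochschild-Kostant-Rosenberg isomorphism identifies the relative periodic cyclic homology of $\Perf(U)$ with $2$-periodized relative de Rham cohomology, equipped with its usual connection.

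\begin{notation}\label{not:setup}
Fix $d\geq27$. Let $V=E^{d-27}\times B$ and $Y_0=E^{d-1}$, so that $Y=Y_0\times B$. Let $M$ be a line bundle on $Y$, let $U$ be the complement of its zero section, and let $\calc$ be given by Theorem \ref{thm:compactification}. Write
\[
\lambda_b:\HP_d(\calc_b)\to\HP_d(\Perf(U_b))=\bigoplus_jH^{d+2j}(U_b,\CC)\to H^d(U_b,\CC)
\]
for restriction followed by projection.
\end{notation}

The variety $U$ is the complement of two disjoint sections in a $\PP^1$-bundle over $Y$. So the groups $H^d(U_b,\CC)$ form a local system on $B$, and $\lambda_b$ is equivariant for $\pi_1(B,b)$. By Theorem \ref{thm:compactification}(2), the image of $\lambda_b$ contains
\[
\omega_b=[\sigma\wedge dz/z].
\]

\begin{lem}\label{lem:gysin}
Let $(\Sigma,s)\to(B,b)$ be a continuous map from a pointed connected manifold. Write $U_\Sigma$ and $M_\Sigma$ for the pullbacks of $U$ and $M$ to $Y_0\times\Sigma$. Suppose that $\omega_b$ extends to a class on $U_\Sigma$. Then there is a class $\widetilde\sigma\in H^{d-1}(Y_0\times\Sigma,\CC)$ that restricts to $[\sigma]$ on $Y_0\times\{s\}$ and satisfies $\widetilde\sigma\cup c_1(M_\Sigma)=0$.
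\end{lem}

\begin{proof}
Up to homotopy, $U_\Sigma\to Y_0\times\Sigma$ is a circle bundle with Euler class $c_1(M_\Sigma)$. Integration along its fibers commutes with restriction to $s$, and sends $\omega_b$ to $\pm2\pi i[\sigma]$. By the Gysin sequence, every fiber integral is annihilated by the Euler class. Take $\widetilde\sigma$ to be the appropriate multiple of the fiber integral of the extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semisimple}]
Let $B=E$. Let $M$ be the pullback of the Poincar\'e bundle on $E\times B$ along the projection of $Y_0$ to its first factor. Choose a noncontractible loop $\Sigma=S^1\to B$ based at $b$. Then $c_1(M_\Sigma)=\alpha\times\theta$, where $\theta$ generates $H^1(S^1,\ZZ)$ and $\alpha\in H^1(Y_0,\ZZ)$ is nonzero. For any $\widetilde\sigma$ that restricts to $[\sigma]$, we have
\[
\widetilde\sigma\cup c_1(M_\Sigma)=([\sigma]\cup\alpha)\times\theta .
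\]
This class is nonzero, because $Y_0$ is a complex torus and the real class $\alpha$ has a nonzero component of type $(0,1)$. By Lemma \ref{lem:gysin}, $\omega_b$ does not extend to the mapping torus $U_\Sigma$. By the Wang sequence, it is therefore not invariant under monodromy.

On the other hand, the Gysin sequence $H^d(Y_0,\CC)\to H^d(U_b,\CC)\to H^{d-1}(Y_0,\CC)$ shows that the representation $H^d(U_b,\CC)$ is an extension of trivial representations. So all of its semisimple subrepresentations are trivial. The image of $\lambda_b$ is a subrepresentation containing $\omega_b$, and hence is not semisimple. It is a quotient of $\HP_d(\calc_b)$, which is therefore not semisimple either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
Let $B=\PP^1$, and let $M$ be the pullback of $\calo_{\PP^1}(1)$. There is a commutative square
\[
\xymatrix{
\HP_d(\calc/\CC)\ar[r]\ar[d]&H^d(U,\CC)\ar[d]\\
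\HP_d(\calc_b)\ar[r]^{\lambda_b}&H^d(U_b,\CC).
}
\]
If the left vertical map were surjective, then $\omega_b$ would extend to $U$. But for any $\widetilde\sigma\in H^{d-1}(Y_0\times\PP^1,\CC)$ that restricts to $[\sigma]$, we have
\[
\widetilde\sigma\cup c_1(M)=[\sigma]\times c_1(\calo_{\PP^1}(1))\neq0 .
\]
This contradicts Lemma \ref{lem:gysin} for $\Sigma=\PP^1$.
\end{proof}

\section{Further directions}\label{sec:further}

The dimension of $A$ enters only through Lemma \ref{lem:relation}. Each odd involution contributes a shift by $1$ to the twist. The number of involutions needed for the relation does not depend on $\dim P$, whereas the negative shift that they produce grows with $\dim P$. The value $\dim P=13$ is the first odd one for which the negative shift is large enough. A shorter relation would lower the bound in our theorems.

\begin{question}
What is the least $d$ for which Theorems \ref{thm:semisimple} and \ref{thm:invariant} hold? In particular, are Deligne's theorems valid for smooth and proper families of $3$-Calabi-Yau categories?
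\end{question}

The proofs of Deligne's theorems rest on polarizations. Our examples show that smoothness, properness and a Calabi-Yau structure together do not provide a substitute. On the other hand, being of geometric origin is not an intrinsic condition.

\begin{question}
Is there an intrinsic positivity condition on a smooth and proper family that implies both statements of Question \ref{q:deligne}? Does the existence of a relative Bridgeland stability condition suffice?
\end{question}

\begin{thebibliography}{BGW26}

\bibitem[AL17]{AL} R. Anno and T. Logvinenko, \emph{Spherical DG-functors}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[Bar03]{Bara} V. Baranovsky, \emph{Orbifold cohomology as periodic cyclic homology}, Internat. J. Math. \textbf{14} (2003).

\bibitem[Bar20]{Bar} F. Barbacovi, \emph{On the composition of two spherical twists}, arXiv:2006.06016.

\bibitem[BD19]{BD} C. Brav and T. Dyckerhoff, \emph{Relative Calabi-Yau structures}, Compos. Math. \textbf{155} (2019).

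\bibitem[BGW26]{BGW} C. Brav, Y. Gao and Z. Wang, \emph{Calabi-Yau dimension and Hochschild traces}, arXiv:2612.28036.

\bibitem[Buc21]{Buc} R.-O. Buchweitz, \emph{Maximal Cohen-Macaulay modules and Tate cohomology}, Math. Surveys Monogr. \textbf{262}, Amer. Math. Soc., 2021.

\bibitem[Del71]{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[Efi20]{Efi} A. I. Efimov, \emph{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. \textbf{222} (2020).

\bibitem[Gai13]{Gai} D. Gaitsgory, \emph{Ind-coherent sheaves}, Mosc. Math. J. \textbf{13} (2013).

\bibitem[Get93]{Get} E. Getzler, \emph{Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology}, Israel Math. Conf. Proc. \textbf{7} (1993).

\bibitem[HLS16]{HLS} D. Halpern-Leistner and I. Shipman, \emph{Autoequivalences of derived categories via geometric invariant theory}, Adv. Math. \textbf{303} (2016).

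\bibitem[Kal17]{Kal} D. Kaledin, \emph{Spectral sequences for cyclic homology}, in: Algebra, geometry, and physics in the 21st century, Progr. Math. \textbf{324}, 2017.

\bibitem[Kel08]{Kel08} B. Keller, \emph{Calabi-Yau triangulated categories}, in: Trends in representation theory of algebras and related topics, Eur. Math. Soc., 2008.

\bibitem[Kel11]{Kel11} B. Keller, \emph{Deformed Calabi-Yau completions}, with an appendix by M. Van den Bergh, J. Reine Angew. Math. \textbf{654} (2011).

\bibitem[KKP08]{KKP} L. Katzarkov, M. Kontsevich and T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. \textbf{78} (2008).

\bibitem[KPS17]{KPS} L. Katzarkov, P. Pandit and T. Spaide, \emph{Calabi-Yau structures, spherical functors, and shifted symplectic structures}, arXiv:1701.07789.

\bibitem[Lee16]{Lee} H. Lee, \emph{Homological mirror symmetry for open Riemann surfaces from pair-of-pants decompositions}, arXiv:1608.04473.

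\bibitem[LP12]{LP} Y. Lekili and T. Perutz, \emph{Arithmetic mirror symmetry for the 2-torus}, arXiv:1211.4632.

\bibitem[Lun10]{Lun} V. Lunts, \emph{Categorical resolution of singularities}, J. Algebra \textbf{323} (2010).

\bibitem[Nee92]{Nee} A. Neeman, \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{25} (1992).

\bibitem[Orl16]{Orl} D. Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016).

\bibitem[Per19]{Per19} A. Perry, \emph{Noncommutative homological projective duality}, Adv. Math. \textbf{350} (2019).

\bibitem[Per22]{Per22} A. Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi-Yau categories}, Compos. Math. \textbf{158} (2022).

\bibitem[PS21]{PS} J. Pascaleff and N. Sibilla, \emph{Fukaya categories of higher-genus surfaces and pants decompositions}, arXiv:2103.03366.

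\bibitem[PVV18]{PVV} A. Petrov, D. Vaintrob and V. Vologodsky, \emph{The Gauss-Manin connection on the periodic cyclic homology}, Selecta Math. \textbf{24} (2018).

\bibitem[Sei11]{Sei} P. Seidel, \emph{Homological mirror symmetry for the genus two curve}, J. Algebraic Geom. \textbf{20} (2011).

\bibitem[ST01]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

\end{thebibliography}

\end{document}
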